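\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\hh}{\mathfrak h}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Kc}{\mathcal K}
\newcommand{\supp}{\operatorname{supp}}
\title{Classification of Positive Decaying Solutions for Fractional Schr\"odinger Equations with Hardy Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the positive solutions of $\Ds u-\tau\mathcal C_{d,s}|x|^{-2s}u+u=u^{p-1}$ in $\R^d\setminus\{0\}$ that vanish at infinity, with no assumption on their energy, Morse index or rate of blow-up at the origin. All dimensions $d>2s$, all subcritical powers and all couplings $0\le\tau\le1$ are covered. Up to translations when $\tau=0$, the solutions are radial and form a single curve, parametrized by the mass $\int u\,dx\in(0,m_*]$. The endpoint is the only solution of finite energy. It has Morse index one and is nondegenerate.
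\end{abstract}

\section{Introduction and main results}

This paper concerns nonnegative solutions of
\begin{equation}\label{eq}
\Ds u-\tau\mathcal C_{d,s}|x|^{-2s}u+u=u^{p-1}\quad\text{in }\R^d_*:=\R^d\setminus\{0\}.
\end{equation}
Here $\mathcal C_{d,s}=2^{2s}\Gamma(\frac{d+2s}4)^2/\Gamma(\frac{d-2s}4)^2$ is the best constant in the fractional Hardy inequality, and throughout the paper
\begin{equation}\label{range}
d\ge1,\qquad 0<s<\min\{1,d/2\},\qquad 0\le\tau\le1,\qquad 2<p<2_s^*:=\frac{2d}{d-2s}.
\end{equation}

For $\tau=0$, uniqueness of positive finite energy solutions of the local equation is Kwong's theorem \cite{Kw}. In the fractional case, Frank and Lenzmann \cite{FL} and Frank, Lenzmann and Silvestre \cite{FLS} proved uniqueness and nondegeneracy of ground states, meaning positive finite energy solutions of Morse index one. On the line, the index condition was removed by Fall and Weth \cite{FW1} in special cases, and by Jiang, Zeng and Zhang \cite{JZZ} in general.

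For $\tau>0$, the local equation was treated by Mukherjee, Nam and Nguyen \cite{MNN}. The work closest to ours is that of Guo, Wu and Zhang \cite[Theorem 1.2]{GWZ}. They showed that for $d\ge3$, $0<s<1$ and $0<\tau\le1$, equation \eqref{eq} has a unique ground state, and that it is nondegenerate.

All these results concern finite energy, whereas \eqref{eq} also allows stronger singularities at the origin. For $s=1$, the radial singular solutions can be studied by ODE methods; see for instance \cite{CCCT}. For $s<1$, Chen and Quaas \cite{CQ} studied isolated singularities of semilinear equations without Hardy term, and Chen and Weth \cite{CW} those of the linear Hardy equation. We are not aware of a global classification for \eqref{eq}, even when $\tau=0$. The purpose of this paper is to give one.

\subsection{Main results}

Put $a:=\tau\mathcal C_{d,s}$ and $H:=\Ds-a|x|^{-2s}+1$. Let $\hh$ be the quadratic form of $H$, and let $X$ be the completion of $C_c^\infty(\R^d_*)$ in the norm $\hh^{1/2}$. Thus $X=H^s(\R^d)$ for $\tau<1$, while $X$ is strictly larger for $\tau=1$. We identify radial functions with functions of $r=|x|$. Integrals without a differential are taken with respect to $dx$, and $B_r$ is the ball of radius $r$ centered at $0$.

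\begin{Definition}
A \emph{decaying solution} is a function $0\le u\in L^1_{\rm loc}(\R^d)\cap L^\infty_{\rm loc}(\R^d_*)$, $u\not\equiv0$, which solves \eqref{eq} in $\mathcal D'(\R^d_*)$ and tends to $0$ at infinity. It has \emph{finite energy} if $u\in X$. The set of decaying solutions that are radial about the origin is denoted by $\Sc$.
\end{Definition}

Local integrability is needed to define $\Ds u$. A decaying solution in $X$ is a weak solution, by density. Conversely, the usual subcritical bootstrap shows that every nontrivial nonnegative weak solution in $X$ is a decaying solution; see \cite[Proposition 3.1]{FLS} and \cite[Lemma A.2]{GWZ}, where this step does not use $d\ge3$.

\begin{Theorem}\label{thm1}
Assume \eqref{range}. If $\tau>0$, every decaying solution belongs to $\Sc$. If $\tau=0$, every decaying solution belongs to $\Sc$ or is a translate of an element of $\Sc\cap X$. Each $u\in\Sc$ is smooth and positive in $\R^d_*$, satisfies $u'(r)<0$ for $r>0$, and is integrable on $\R^d$.
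\end{Theorem}

Our main result describes $\Sc$ completely.

\begin{Theorem}\label{thm2}
Assume \eqref{range}.
\begin{enumerate}
\item[(1)] The set $\Sc$ contains exactly one solution $Q$ of finite energy. The operator $L_+:=H-(p-1)Q^{p-2}$ has Morse index one in $L^2(\R^d)$. Its kernel is $\{0\}$ if $\tau>0$, and $\operatorname{span}\{\partial_1Q,\dots,\partial_dQ\}$ if $\tau=0$.
\item[(2)] Let $m_*:=\int Q$. The map $u\mapsto\int u$ is a homeomorphism from $\Sc\subset L^1(\R^d)$ onto $(0,m_*]$.
\end{enumerate}
\end{Theorem}

Thus, for $\tau>0$, there is exactly one decaying solution of each mass $m\le m_*$, and none of larger mass. It has infinite energy unless $m=m_*$. In particular,
\[
\|u\|_1\le\|Q\|_1\quad\text{for every decaying solution $u$, with equality only for $u=Q$.}
\]
The theorem contains \cite[Theorem 1.2]{GWZ} and removes its assumptions of finite energy, Morse index one and $d\ge3$. We do not determine the exact rate of blow-up of the singular solutions, and we do not treat $\tau<0$ or $p\ge2_s^*$.

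The proof of Theorem \ref{thm2} has three steps.

In the first step we prove (1). If the second radial eigenvalue of $L_+$ were nonpositive, we could truncate the potential so that this eigenvalue becomes zero. Its eigenfunction $h$ changes sign once, by the oscillation theorem of \cite{FLS}. We show that the truncation acts only where $h>0$, and that $h/Q$ decreases there. This contradicts the dilation identity. Monotonicity of a second radial eigenfunction on its inner nodal ball appears in Fall and Weth \cite{FW2}. Fan, Li and Zhang \cite{FLZ} combined a monotone quotient $h/Q$ with the dilation identity for the Choquard equation.

In the second step we construct a substitute for shooting from infinity. Integrating \eqref{eq} over exteriors of balls produces a \emph{monotone operator} on the cone of radially nonincreasing functions. The positivity behind this is a form of the monotonicity formula of Cabr\'e and Sire \cite{CS} and of \cite{FLS}. For every $m>0$, the associated variational inequality has a unique solution $u_m$, and $u_m$ has mass $m$. Either $u_m\in\Sc$, or $u_m$ is constant on a ball and solves \eqref{eq} outside it.

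In the third step we bound the energy of solutions of the second kind by a Pohozaev inequality. The curve $m\mapsto u_m$ can therefore pass from one kind to the other only at a finite energy solution, that is, at $m=m_*$. No asymptotic analysis of the singularity is needed.

Section \ref{s2} proves Theorem \ref{thm2} (1), and Section \ref{s3} proves Theorem \ref{thm2} (2). Appendix \ref{app} contains two maximum principle lemmas, which are used throughout, and the proof of Theorem \ref{thm1}.

\section{Nondegeneracy and Uniqueness of Finite Energy Solutions}\label{s2}

Let $K(x)=c_{d,s}|x|^{-d-2s}$ be the kernel of $\Ds$. A \emph{cutoff} is a radial function in $C_c^\infty(\R^d,[0,1])$ that equals $1$ near $0$. We use interior regularity for $\Ds$ (see \cite{Si}) and the following known facts.

\begin{enumerate}
\item[(F1)] $H^s\subset X\hookrightarrow H^t$ for every $t<s$ \cite[Theorem 1.2]{Fr}. Hence $X\hookrightarrow L^q$ for $2\le q<2_s^*$. For $V\in L^{p/(p-2)}$, the form $\int Vf^2$ is weakly continuous on $X$ and infinitesimally form bounded. The spectrum of $H-V$ below $1$ is therefore discrete, and the min--max values depend continuously on $V$.
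\item[(F2)] By the ground state representation \cite{FLSe}, $f\in X$ implies $f_\pm\in X$ and $\hh(f_+,f_-)=-\iint K(x-y)f_+(x)f_-(y)\,dx\,dy$. By the localization formula, multiplication by a cutoff is bounded on $X$.
\item[(F3)] Let $V$ be radial, nondecreasing, bounded and Lipschitz. Suppose that $\Ds+V$ has two radial eigenvalues below its essential spectrum. Then its second radial eigenfunction, suitably signed, is nonnegative in some ball $B_r$ and nonpositive outside it \cite[Theorem 2.3]{FLS}.
\end{enumerate}

Fix $Q\in\Sc\cap X$. For radial $V$, let $\lambda_2(V)$ be the second min--max value of $H-V$ on radial functions. The words ``near $0$'' refer to a punctured ball.

\begin{Lemma}\label{origin}
Let $0\le y\in X$ be radial and continuous in $\R^d_*$.
\begin{enumerate}
\item[(1)] Suppose that $y$ has compact support, that $0\le W\le(p-1)Q^{p-2}$, and that $(H-W)y$ and $(H-W)Q$ are bounded near $0$. Then $y\le CQ$.
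\item[(2)] Suppose that $\liminf_{r\to0}y>0$ and that $(H-Q^{p-2})y$ is bounded below near $0$. Then $\liminf_{r\to0}y/Q>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $a=0$, then $Q$ is bounded, and so is the function $y$ in (1), by regularity. Both claims follow. Let $a>0$.

For small $\delta$ we have the following comparison principle. If $0\le W\le(p-1)Q^{p-2}$, $f\in X$, $f\le0$ outside $B_\delta$, and $(H-W)f\le0$ in $B_{2\delta}\setminus\{0\}$, then $f\le0$. Indeed, by (F2) we may test with $f_+$. H\"older's inequality then gives $\hh[f_+]\le\int Wf_+^2\le\frac12\hh[f_+]$.

(1) Choose a cutoff $\chi$ and $\eta>0$ with $\psi:=Q-\eta\chi>0$. Because of the Hardy term, $(H-W)\psi\to+\infty$ at $0$. Apply the comparison principle to $y-C\psi$, with $\delta$ small and then $C$ large.

(2) Choose a cutoff $\chi$ and $\eta>0$ with $y-\eta\chi\ge0$. For small $\delta$ we have $(H-Q^{p-2})(y-\eta\chi)\ge1$ in $B_{2\delta}\setminus\{0\}$. If $\chi_1$ is a cutoff supported in $B_\delta$, then $(H-Q^{p-2})(\chi_1Q)$ is bounded there. Hence $\eta_1\chi_1Q\le y-\eta\chi$ for small $\eta_1>0$.
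\end{proof}

\begin{Lemma}\label{dil}
Let $0\le W\le(p-1)Q^{p-2}$. Let $h\in X$ be a radial solution of $(H-W)h=0$ that is nonnegative and nonincreasing near $0$. Then
\begin{equation}\label{dilid}
\int h\Big[2s(Q^{p-1}-Q)+\big((p-1)Q^{p-2}-W\big)rQ'\Big]=0.
\end{equation}
In particular, the functions $\Pi_\beta:=(2s-\beta(p-2))Q^p-2sQ^2$ satisfy
\begin{equation}\label{poh}
\int_{B_r}\Pi_{d/p}\ge0\quad\text{for all }r>0.
\end{equation}
\end{Lemma}

\begin{proof}
Let $Q_\lambda=Q(\lambda\,\cdot)$ with $\lambda>1$. Test the equation of $Q_\lambda$ with $h$, and that of $h$ with $Q_\lambda$. Subtracting the same relation at $\lambda=1$, we get
\[
(\lambda^{2s}-1)\int h(Q_\lambda^{p-1}-Q_\lambda)+\int h\big[Q_\lambda^{p-1}-Q^{p-1}-W(Q_\lambda-Q)\big]=0.
\]
Divide by $\lambda-1$. By monotonicity and (F1), $|h|+Q\le C(1+r^{-\sigma})$ for some $\sigma<d/p$. The second integrand is then bounded by
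\[
C(1+r^{-\sigma(p-1)})\frac{Q-Q_\lambda}{\lambda-1}.
\]
Since $(1+r^{-\sigma(p-1)})Q\in L^1$, scaling shows that these majorants converge in $L^1$ as $\lambda\downarrow1$. This gives \eqref{dilid}.

Taking $h=Q$ and $W=Q^{p-2}$ yields $\int\Pi_{d/p}=0$. Since $2sp>d(p-2)$ and $Q$ decreases, $\Pi_{d/p}$ changes sign once, from positive to negative. This proves \eqref{poh}.
\end{proof}

\begin{Proposition}\label{radial}
Every $Q\in\Sc\cap X$ satisfies $\lambda_2\big((p-1)Q^{p-2}\big)>0$.
\end{Proposition}

\begin{proof}
Suppose not. For $0\le\ell\le\infty$ put
\[
g=(p-2)\min\{Q,\ell\}^{p-1},\qquad W=Q^{p-2}+g/Q,\qquad U=ar^{-2s}+W.
\]
The functions $g,W,U$ are nonincreasing in $r$, and
\begin{equation}\label{Qg}
(H-W)Q=-g.
\end{equation}
For $\ell=0$, the positive function $Q$ is a zero mode of $H-W$. By (F2), zero is then the lowest eigenvalue and is simple, so $\lambda_2(W)>0$. For $\ell=\infty$ we have $\lambda_2(W)\le0$ by assumption. By continuity we can fix $\ell\in(0,\infty]$ with $\lambda_2(W)=0$. Define $R\ge0$ by $\{Q>\ell\}=B_R$.

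\smallskip
\emph{Step 1: a zero mode with one sign change.} We approximate as in \cite[Proposition 2.1]{GWZ}. Let $U_n=(\min\{U,n\}-1/n)_+$. The second radial min--max value $\mu_n$ of $\Ds+1-U_n$ is nonnegative, because $U_n\le U$. It tends to $0$, because $C_c^\infty(\R^d_*)$ is dense in $X$. For large $n$, (F3) gives an $L^2$-normalized eigenfunction $h_n$ with one sign change.

The inequality $\hh[h_n]-\int Wh_n^2\le\mu_n$ shows that $h_n$ is bounded in $X$ and that $\int Wh_n^2\ge1-\mu_n$. By (F1), a weak limit $h$ is nonzero. It solves $(H-W)h=0$, and there is $r_0\in[0,\infty]$ with
\[
h\ge0\ \text{ in }B_{r_0},\qquad h\le0\ \text{ outside }B_{r_0}.
\]
Testing \eqref{Qg} with $h$ gives
\begin{equation}\label{gh}
\int gh=0.
\end{equation}
Hence $0<r_0<\infty$, and $h_+,h_-\not\equiv0$.

By regularity, $h\in C^1(\R^d_*)\cap C^{2s+\epsilon}_{\rm loc}(\R^d_*)$, $h$ is smooth for $r\ne0,R$, and $h\to0$ at infinity. In $B_{r_0}\setminus\{0\}$ we have $\Ds h_+=(U-1)h_+-K*h_-$. By \eqref{Kmon} and Lemma \ref{mp}, $h$ is positive and strictly decreasing in $B_{r_0}$.

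In Steps 2 and 3 we assume $R>0$, so that $g$ is bounded. Lemma \ref{origin} (1), applied to $\chi h$ with a cutoff supported in $B_{r_0}$, then gives
\begin{equation}\label{hQ}
h\le CQ.
\end{equation}

\emph{Step 2: $R\le r_0$.} Suppose $R>r_0$, so that $Q(r_0)>\ell$. By \eqref{hQ}, there is a least $c>0$ with $h\le c(Q-\ell)$ in $B_{r_0}$. The function $y=cQ-h$ satisfies $y\ge c\min\{Q,\ell\}$ everywhere. By \eqref{Qg}, it solves $\Ds y=f(r,y)$ with
\[
f(r,t)=U(r)\max\big\{t,\,c\min\{Q(r),\ell\}\big\}-cg(r)-t.
\]
We check that the continuous function $f$ is nonincreasing in $r$. For $r<R$ this is clear, since $g$ is constant there. For $r>R$ and $t\le cQ(r)$, we have $f+t=c(ar^{-2s}Q+Q^{p-1})$, which decreases. For $r>R$ and $t>cQ(r)$,
\[
\partial_rf=U't-cg'\le c(U'Q-g')=-2sac\,r^{-2s-1}Q\le0.
\]
By Lemma \ref{mp}, $y$ is decreasing. Hence $y\ge y(r_0)=cQ(r_0)$ in $B_{r_0}$.

Moreover, $(H-Q^{p-2})y=-gh/Q$ is bounded near $0$. Lemma \ref{origin} (2) gives $y\ge\eta Q$ in $B_{r_0}$ for some $\eta>0$. Therefore
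\[
c(Q-\ell)-h=y-c\ell\ge\Big(1-\frac{\ell}{Q(r_0)}\Big)\eta Q\quad\text{in }B_{r_0}.
\]
This contradicts the minimality of $c$.

\smallskip
\emph{Step 3: $h/Q$ is nonincreasing in $B_{r_0}$.} Fix $0<\varepsilon<h(0+)$ with $\varepsilon\ne h(R)-Q(R)h'(R)/Q'(R)$. Put $\psi=(h-\varepsilon)/Q$ and $z_c=h-cQ-\varepsilon$. Then
\begin{equation}\label{zc}
\Ds z_c=(U-1)(z_c+\varepsilon)+cg.
\end{equation}
Call $c\in[0,\sup\psi)$ \emph{good} if, for some $\varrho>0$, we have $z_c\ge0$ in $B_\varrho$ and $z_c\le0$ outside $B_\varrho$. By Step 1, $c=0$ is good. An increasing limit of good values is good, provided it is less than $\sup\psi$.

Let $c$ be good. In $B_\varrho\setminus\{0\}$, the function $y=(z_c)_+$ solves
\[
\Ds y=(U-1)(y+\varepsilon)+cg-K*(z_c)_-.
\]
By \eqref{Kmon} and Lemma \ref{mp}, $z_c$ is positive and decreasing in $B_\varrho$. There we also have
\[
(H-Q^{p-2})z_c=gh/Q+\varepsilon(ar^{-2s}+Q^{p-2}-1)\ge-\varepsilon.
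\]
Lemma \ref{origin} (2), applied to $\chi z_c$ with a cutoff supported in $B_\varrho$, gives $\liminf_{r\to0}\psi>c$.

Next, $z_c'(\varrho)<0$. Otherwise $z_c(\varrho)=z_c'(\varrho)=0$, and the choice of $\varepsilon$ forces $\varrho\ne R$. Then \eqref{zc} gives $\partial_r\Ds z_c(\varrho)=\varepsilon U'(\varrho)+cg'(\varrho)\le0$, which contradicts Lemma \ref{trans}.

Thus $\psi>c$ on $(0,\varrho)$, $\liminf_{r\to0}\psi>c$, $\psi'(\varrho)<0$, and $\psi\le c$ on $[\varrho,\infty)$. It follows that all values slightly larger than $c$ are good. Consequently every $c\in[0,\sup\psi)$ is good, and $\psi_+$ is nonincreasing. Now let $\varepsilon\to0$.

\smallskip
\emph{Step 4: the contradiction.} Put $\phi=h/Q$ and $\Psi(t)=(p-2)\int_0^t(\xi^{p-1}-\ell^{p-1})_+\,d\xi$. Then
\[
\Psi'(Q)=(p-2)Q^{p-1}-g=\big((p-1)Q^{p-2}-W\big)Q.
\]
By \eqref{dilid} and \eqref{gh}, for every $\beta\in\R$,
\begin{equation}\label{final}
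\int\phi\,(\Pi_\beta+E_\beta)=0,\qquad E_\beta:=\beta Q\Psi'(Q)+r\partial_r\Psi(Q).
\end{equation}
Choose $\beta_0$ so that $\Pi_{\beta_0}=2sQ^2\big((Q/Q(r_0))^{p-2}-1\big)$. This function is positive for $r<r_0$ and negative for $r>r_0$. If $R=0$, then $E_{\beta_0}=0$, and \eqref{final} is already impossible.

If $R>0$, take $\beta=\max\{\beta_0,d/p\}$. Outside $B_{r_0}$ we have $E_\beta=0$ by Step 2, and $\Pi_\beta\le\Pi_{\beta_0}<0$. This region therefore contributes a positive amount to \eqref{final}.

Let $r\le r_0$. Then $\int_{B_r}\Pi_\beta\ge0$: this is clear if $\beta=\beta_0$, and it is \eqref{poh} if $\beta=d/p$. Also $t\Psi'(t)\ge p\Psi(t)$, since the difference vanishes for $t\le\ell$ and has derivative $(p-1)(p-2)\ell^{p-1}$ for $t>\ell$. Integration by parts gives
\[
\int_{B_r}E_\beta=\int_{B_r}\big(\beta Q\Psi'(Q)-d\Psi(Q)\big)+d|B_r|\Psi(Q(r))\ge0.
\]
In $B_{r_0}$ the function $\phi$ is bounded, nonnegative and nonincreasing. By the layer cake formula, $B_{r_0}$ contributes a nonnegative amount to \eqref{final}. This is a contradiction.
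\end{proof}

\subsection{Full-space nondegeneracy and uniqueness}

The next lemma does not require finite energy.

\begin{Lemma}\label{odd}
Let $u\in\Sc$, and let $f\in C_c^\infty(\R^d_*)$ be odd with respect to a hyperplane through $0$. Then
\begin{equation}\label{oddineq}
\hh[f]-(p-1)\int u^{p-2}f^2\ge2sa\int\frac{u}{r^{2s+1}|u'|}f^2.
\end{equation}
\end{Lemma}

\begin{proof}
Let the hyperplane be $\{x_1=0\}$, with reflection $z\mapsto z^*$. By approximation in $H^1$, we may assume that $f$ vanishes near it. The function $\psi=u(\cdot-te_1)-u(\cdot+te_1)$ is odd, and positive in $\Sigma=\{x_1>0\}$. For small $t>0$,
\[
\int f\Ds f-\int\frac{f^2}{\psi}\Ds\psi=\iint_{\Sigma^2}\big(K(x-z)-K(x-z^*)\big)\psi(x)\psi(z)\Big(\frac{f(x)}{\psi(x)}-\frac{f(z)}{\psi(z)}\Big)^2dx\,dz\ge0.
\]
As $t\to0$, equation \eqref{eq} shows that, uniformly on $\supp f$,
\[
\frac{\Ds\psi}{\psi}\to ar^{-2s}+(p-1)u^{p-2}-1+\frac{2sa\,u}{r^{2s+1}|u'|}.\qedhere
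\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} (1)]
Let $Q\in\Sc\cap X$. By density and Fatou's lemma, \eqref{oddineq} holds for $u=Q$ and all odd $f\in X$. Hence every eigenfunction of $L_+$ with negative eigenvalue is even with respect to all hyperplanes through $0$, and so is radial. If $\tau>0$, the same holds for the eigenvalue zero.

Since $L_+Q=-(p-2)Q^{p-1}$, Proposition \ref{radial} shows that the Morse index is one, and that the kernel is trivial for $\tau>0$. For $\tau=0$, \cite[Theorem 3.3]{FLS} states that the kernel at a positive solution of index one is spanned by the partial derivatives.

It remains to prove existence and uniqueness. Let $\mathcal D$ be the set of nonnegative radially nonincreasing $u$ with $\|u\|_p=1$. It is connected in $L^p$. Let $G=H^{-1}:L^{p'}\to X$. Since $Gf$ minimizes $\frac12\hh[v]-\int fv$, rearrangement of a minimizing sequence shows that $G$ preserves nonnegative radially nonincreasing functions. So
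\[
Tu:=G(u^{p-1})/\|G(u^{p-1})\|_p
\]
maps $\mathcal D$ into itself. Its fixed points are exactly the functions $Q/\|Q\|_p$ with $Q\in\Sc\cap X$.

Put $J(u)=\int u^{p-1}G(u^{p-1})$. The H\"older and Cauchy--Schwarz inequalities give
\[
0<J(u)\le\|G(u^{p-1})\|_p=\int(Tu)^{p-1}G(u^{p-1})\le J(Tu)^{1/2}J(u)^{1/2}.
\]
Thus $J(Tu)\ge J(u)$, with equality only if $Tu=u$. It also follows that each orbit is eventually bounded in $X$. By (F1) and Helly's theorem, it is precompact in $L^p$. Hence each orbit accumulates at a fixed point.

Extend $T$ to a $C^1$ map near a fixed point $u=Q/\|Q\|_p$ in $L^p_{\rm rad}$ by using $u_+^{p-1}$. Its derivative at $u$ is the compact operator
\[
f\mapsto(p-1)P\,G(Q^{p-2}f),\qquad Pf:=f-u\int u^{p-1}f.
\]
An eigenfunction $f$ with eigenvalue $\mu\ne0$ satisfies $\int Q^{p-1}f=0$ and $Hf=(p-1)\mu^{-1}Q^{p-2}f$. So $\mu>0$. If $\mu\ge1$, the form of $L_+$ would be nonpositive on $\operatorname{span}\{Q,f\}$, contrary to Proposition \ref{radial}. The spectral radius is therefore less than one, and every fixed point attracts a neighborhood.

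The basins of attraction are thus open and disjoint, and they cover the connected set $\mathcal D$. Hence there is exactly one fixed point.
\end{proof}

\section{Classification of Decaying Solutions}\label{s3}

We first write \eqref{eq} in integrated form. Put $F(u)=a|x|^{-2s}u+u^{p-1}$ and $M_u(r)=\int_{B_r}u$. For $0<r\le b$ define
\[
k(r,b)=k(b,r)=\int_{B_r}\int_{B_b^c}K(x-y)\,dy\,dx\in(0,\infty].
\]
This is the value of the form of $\Ds$ on $\mathbf 1_{B_r}$ and $\mathbf 1_{B_b}$. The function $k(r,\cdot)$ is continuous with values in $(0,\infty]$. It increases on $(0,r)$ and decreases on $(r,\infty)$. Its derivative with respect to $|B_b|$ is $K*\mathbf 1_{B_r^c}(b)$ on the first interval, and $-K*\mathbf 1_{B_r}(b)$ on the second. By \eqref{Kmon},
\begin{equation}\label{convex}
k(r,b)\text{ is a convex function of }|B_b|\text{ on each of the intervals }b<r\text{ and }b>r.
\end{equation}
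For $r<b$ we have $k(r,b)\le C\int_{B_r}(b-|x|)^{-2s}\le Cr^db^{-s}(b-r)^{-s}$. Since $d>2s$, this gives, for all $r,b>0$,
\begin{equation}\label{khat}
\widehat k(r,b):=\int_{B_b}k(r,|x|)\le Cb^d\min\{r,b\}^d\max\{r,b\}^{-2s}.
\end{equation}
By homogeneity and \eqref{khat}, $\widehat k$ extends continuously to $[0,\infty)^2$ and vanishes on the axes.

Let $u\ge0$ be radially nonincreasing and locally integrable, with $u\to0$ at infinity. Write $u=\int\mathbf 1_{B_r}\,d\sigma_u(r)$, where $\sigma_u=-du$ is a positive measure on $(0,\infty)$. Define the \emph{flux}
\[
\Phi_u(b)=\int k(r,b)\,d\sigma_u(r)\in[0,\infty].
\]
It is lower semicontinuous, by Fatou's lemma. By \eqref{khat} and Fubini's theorem,
\begin{equation}\label{flux}
\int_{B_b}\Phi_u\le Cb^{d-2s}M_u(b),\qquad \int u\,\Ds\varphi=-\int_0^\infty\Phi_u\,\varphi'\,dr
\end{equation}
for radial $\varphi\in C_c^\infty(\R^d_*)$. Let $\Kc$ be the cone of those $u$ which are integrable on $\R^d$. For $u\in\Kc$ and $m>0$, put
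\[
N_{m,u}(r)=\Phi_u(r)+M_u(r)+\int_{B_r^c}F(u)-m,\qquad \Lambda_{m,u}(r)=\int_{B_r}N_{m,u}.
\]
By \eqref{flux}, $u$ solves \eqref{eq} in $\R^d_*$ if and only if $N_{m,u}$ is a.e.\ constant.

\begin{Lemma}\label{integr}
Let $u$ be a radially nonincreasing decaying solution. Then $u\in\Kc$, and $N_{m,u}=0$ a.e.\ for $m=\int u$.
\end{Lemma}

\begin{proof}
By \eqref{flux}, $\Phi_u$ agrees a.e.\ with a nonnegative function whose derivative is $|\partial B_r|(F(u)-u)$. For large $r$ we have $F(u)\le u/2$, so $u$ is integrable. The first part of \eqref{flux} now shows that the limit of this function at infinity is $0$. Hence $\Phi_u(r)=\int_{B_r^c}(u-F(u))$ a.e.
\end{proof}

Every element of $\Sc$ therefore solves the following problem, with $m$ equal to its mass:
\begin{equation}\tag{$P_m$}
u\in\Kc,\qquad \Lambda_{m,u}\ge0\ \text{ on }(0,\infty),\qquad \Lambda_{m,u}=0\ \text{ on }\supp\sigma_u.
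\end{equation}
This is a variational inequality on $\Kc$. Indeed, Tonelli's theorem gives, for $u,v\in\Kc$,
\begin{equation}\label{pair}
\int\Lambda_{m,u}\,d\sigma_v=\int N_{m,u}\,v=\int\Phi_uv+\int M_uv+\int M_vF(u)-m\int v.
\end{equation}
Suppose that $\int N_{m,u}u\le0$, as holds for every solution of $(P_m)$. Since $\int M_uu=\frac12(\int u)^2$, we get $\int u\le2m$ and $\int M_uu^{p-1}\le2m^2$. Using $M_u(r)\ge|B_r|u(r)$ and the monotonicity of $u$, we obtain
\begin{equation}\label{apriori}
\int u\le2m,\qquad u(r)\le\big(2m/|B_r|\big)^{2/p}.
\end{equation}

\begin{Lemma}\label{compact}
Let $m_n\to m>0$, and let $u_n\in\Kc$ satisfy \eqref{apriori} with $m_n$ in place of $m$. Along a subsequence, $u_n\to u\in\Kc$ a.e., $\sigma_{u_n}\to\sigma_u$ vaguely, and $\Lambda_{m_n,u_n}\to\Lambda_{m,u}$ locally uniformly on $(0,\infty)$.
\end{Lemma}

\begin{proof}
The first two claims follow from Helly's theorem. For the third, write
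\[
\Lambda_{m,u}(b)=\int\widehat k(r,b)\,d\sigma_u(r)+\int(|B_b|-|B_{|x|}|)_+u+\int\min\{|B_b|,|B_{|x|}|\}F(u)-m|B_b|.
\]
Let $b$ range in a compact subset of $(0,\infty)$. In the first integral, the regions $r\le\delta$ and $r>1/\delta$ contribute at most $CM_{u_n}(\delta)$ and $Cu_n(1/\delta)$. Both are uniformly small by \eqref{apriori}.

Near $0$, the other integrands are dominated by $C(r^{-2d/p}+r^{-d+2d/p})$, which is integrable there. Finally, $\int_{B_L^c}F(u_n)\le2m_n(aL^{-2s}+u_n(L)^{p-2})$ is uniformly small for large $L$.
\end{proof}

\begin{Lemma}\label{structure}
Let $u$ solve $(P_m)$, and write $N=N_{m,u}$ and $\Lambda=\Lambda_{m,u}$. There is $\rho\in[0,\infty)$ such that $\Lambda>0$ on $(0,\rho)$ and $\Lambda=0$ on $(\rho,\infty)$. Moreover,
\[
\int u=m,\qquad \Phi_u\le m,\qquad F(u)\in L^1(\R^d).
\]
If $\rho=0$, then $u\in\Sc$. If $\rho>0$, then $u$ is constant in $B_\rho$, $N\le0$ on $[\rho,\infty)$, and $\int F(u)>m$.
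\end{Lemma}

\begin{proof}
By \eqref{apriori}, $\Lambda$ is finite and continuous. By \eqref{flux},
\begin{equation}\label{limit}
\Lambda(r)/|B_r|\to\int u-m\quad\text{as }r\to\infty.
\end{equation}
Hence $\int u\ge m$. In particular $u\ne0$, and the set $Z=\{r>0:\Lambda(r)=0\}$ is not empty.

We claim that $N\le0$ on $Z$. If $N(r)>0$ at some $r\in Z$, then lower semicontinuity gives $N>0$ near $r$. So $\Lambda<0$ just to the left of $r$, which is impossible.

Let $(r_1,r_2)$ be a component of $\{\Lambda>0\}$. Then $u$ is constant on it. On this interval, the derivative of $N-\Phi_u$ with respect to $|B_r|$ is $u-F(u)$, which is nondecreasing. Together with \eqref{convex}, this shows that $N$ is convex in $|B_r|$ on $(r_1,r_2)$. By monotone and dominated convergence, $N$ is continuous up to each endpoint that lies in $(0,\infty)$.

If $0<r_1<r_2<\infty$, then $N\le0$ at both endpoints, and hence on the whole interval. This contradicts $\Lambda>0$. If $r_2=\infty$, then $r_1\in Z$ and $u=0$ beyond $r_1$. So $N(r_1)=\Phi_u(r_1)+\int u-m>0$, which is again impossible. Thus the only possible component is an interval $(0,\rho)$ with $\rho<\infty$.

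Now \eqref{limit} gives $\int u=m$. Since $N\le0$ on $Z$, we have $\Phi_u(r)\le m$ and $\int_{B_r^c}F(u)\le m$ for $r\in Z$. If $\rho=0$, this gives the stated bounds, and $N=0$ a.e., so $u\in\Sc$.

If $\rho>0$, then $u$ is bounded, so $F(u)\in L^1$. On $(0,\rho)$ the flux increases from $0$ to $\Phi_u(\rho)\le m$. Finally, $N(0+)=\int F(u)-m$ must be positive. Otherwise convexity would give $N\le0$, and hence $\Lambda\le0$, on $(0,\rho)$.
\end{proof}

The following positivity makes $N_{m,\cdot}$ a monotone operator.

\begin{Lemma}\label{positive}
If $u_1,u_2\in\Kc$ have bounded fluxes, then $\int(\Phi_{u_1}-\Phi_{u_2})(u_1-u_2)\ge0$.
\end{Lemma}

\begin{proof}
The integral equals $\iint\widehat k\,d\sigma\,d\sigma$ with $\sigma=\sigma_{u_1}-\sigma_{u_2}$, and the double integral converges absolutely. By truncation, we may assume that $\sigma$ is finite and compactly supported. Since $\widehat k$ vanishes on the axes, we may add a point mass at $0$ so that $\sigma$ has total mass zero. Since $\widehat k$ is continuous, we may further assume that $\sigma$ has a density in $C_c^\infty(0,\infty)$ with integral zero.

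Then $w=\int\mathbf 1_{B_r}\,d\sigma(r)$ belongs to $C_c^\infty(\R^d_*)$, and its flux is $\int_{B_r}\Ds w$. The radial function $M=M_w-\int w$ belongs to $C_c^\infty(\R^d)$. Integrating by parts,
\[
\iint\widehat k\,d\sigma\,d\sigma=-\int M\Ds w=-\int w\Ds M=-\int_0^\infty M'\,\Ds M\,dr.
\]
Put $y_t=(t-\Delta)^{-1}M$, a radial Schwartz function. Then $-\Ds M=\frac{\sin\pi s}{\pi}\int_0^\infty t^{s-1}\Delta y_t\,dt$. Since $M=ty_t-\Delta y_t$,
\[
\int_0^\infty M'\,\Delta y_t\,dr=t(d-1)\int_0^\infty\frac{(y_t')^2}{r}\,dr+\frac12\big(\Delta y_t(0)\big)^2\ge0.\qedhere
\]
\end{proof}

\begin{Proposition}\label{shoot}
For every $m>0$, problem $(P_m)$ has exactly one solution $u_m$. The map $m\mapsto u_m$ is continuous into $L^1(\R^d)$, and $m\mapsto\Lambda_{m,u_m}(r)$ is continuous for each $r>0$.
\end{Proposition}

\begin{proof}
\emph{Existence.} Let $E_n=\{j/n:1\le j\le n^2\}$. Let $\Delta_n$ be the simplex of all $v\in\Kc$ with $\supp\sigma_v\subset E_n$ and $\int v\le3m$. A continuous vector field on a compact convex subset of a Euclidean space admits a solution of the associated variational inequality \cite{HS}. So there is $u_n\in\Delta_n$ with
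\[
\int N_{m,u_n}(v-u_n)\ge0\quad\text{for all }v\in\Delta_n.
\]
Taking $v=0$ shows that $u_n$ satisfies \eqref{apriori}. The constraint $\int v\le3m$ is therefore inactive. By \eqref{pair}, $\Lambda_{m,u_n}\ge0$ on $E_n$, with equality on $\supp\sigma_{u_n}$.

Take a limit $u$ as in Lemma \ref{compact}. Every point of $\supp\sigma_u$ is a limit of points of $\supp\sigma_{u_n}$. Hence $u$ solves $(P_m)$.

\emph{Uniqueness.} Let $u_1,u_2$ be solutions. Put $w=u_1-u_2$ and $M=M_{u_1}-M_{u_2}$. By Lemma \ref{structure}, $M(0)=M(\infty)=0$, and all integrals below converge. Write $F(u_1)-F(u_2)=Vw$, where
\[
V=ar^{-2s}+(p-1)\int_0^1\big(tu_1+(1-t)u_2\big)^{p-2}dt
\]
is nonincreasing in $r$. Problem $(P_m)$ gives $\int N_{m,u_i}u_j\ge0$, with equality for $i=j$. By \eqref{pair} and Lemma \ref{positive},
\[
0\ge\int(N_{m,u_1}-N_{m,u_2})w\ge\int Mw+\int VMw=\frac12\int_{(0,\infty)}M^2\,d(-V).
\]
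There is no boundary term at $0$, because $V(r)|M(r)|\le C\int_{B_r}(F(u_1)+F(u_2))\to0$.

Thus $M=0$ on $\supp dV$. On each complementary interval, $u_1$ and $u_2$ are constant. So $M$ is affine in $|B_r|$ there, and it vanishes at both ends. Hence $M\equiv0$ and $u_1=u_2$.

\emph{Continuity.} Let $m_n\to m$. By Lemma \ref{compact} and uniqueness, every subsequence has a further subsequence along which $u_{m_n}\to u_m$ a.e.\ and the functions $\Lambda$ converge. The masses converge by Lemma \ref{structure}. Hence $u_{m_n}\to u_m$ in $L^1$.
\end{proof}

Let $\rho(m)$ be the radius that Lemma \ref{structure} associates with $u_m$. In the next two lemmas, constants depend only on $d,s,\tau,p$.

\begin{Lemma}\label{plateau}
If $\rho(m)>0$, then $u_m\in H^s(\R^d)$ and $C^{-1}\le\hh[u_m]\le Cm$.
\end{Lemma}

\begin{proof}
Write $u=u_m$, $\rho=\rho(m)$ and $N=N_{m,u}$. Let $\alpha$ be the value of $u$ in $B_\rho$. For $v\in\Kc$ with $v(0+)=\alpha$, Tonelli's theorem gives
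\begin{equation}\label{Nv}
\begin{aligned}
\int N\,d\sigma_v={}&\frac12\iint K(x-y)\big(u(x)-u(y)\big)\big(v(x)-v(y)\big)\,dx\,dy\\
&+\int\big(u-F(u)\big)v+\alpha\Big(\int F(u)-m\Big).
\end{aligned}
\end{equation}
For $v=u$ the left side is nonpositive, by Lemma \ref{structure}. Since $\int F(u)>m$, we conclude that $u\in H^s$ and
\begin{equation}\label{nehari}
\hh[u]\le\|u\|_p^p.
\end{equation}

Now let $u^\lambda=u(\cdot/\lambda)$ and $f=u^\lambda-u\ge0$, where $\lambda>1$. Since $N=0$ a.e.\ on $(\rho,\infty)$, Fubini's theorem gives $\int N\,d\sigma_{u^\lambda}=0$ for a.e.\ $\lambda>1$. For these $\lambda$, subtracting the two instances of \eqref{Nv} yields $\hh(u,f)\ge\int u^{p-1}f$. Equivalently,
\begin{equation}\label{dilineq}
\tfrac12\hh[u^\lambda]-\tfrac12\hh[u]\ge\int u^{p-1}f+\tfrac12\hh[f].
\end{equation}
By scaling, the left side is $O(\lambda-1)$ as $\lambda\downarrow1$. Hence $\|f\|_p^2\le C\hh[f]=O(\lambda-1)$. Also $\|f\|_1=(\lambda^d-1)m$. Interpolation gives $\|f\|_2^2=o(\lambda-1)$. Since $u$ is bounded, Taylor's formula then shows that
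\[
\int u^{p-1}f=\frac1p(\lambda^d-1)\|u\|_p^p+o(\lambda-1).
\]
Divide \eqref{dilineq} by $\lambda-1$ and let $\lambda\downarrow1$. We obtain $\frac{d-2s}2\hh[u]+s\|u\|_2^2\ge\frac dp\|u\|_p^p$. With \eqref{nehari} and H\"older's inequality, this gives
\[
\Big(\frac dp-\frac{d-2s}2\Big)\|u\|_p^p\le s\|u\|_2^2\le s\,m^{\frac{p-2}{p-1}}\|u\|_p^{\frac p{p-1}}.
\]
The coefficient on the left is positive, because $p<2_s^*$. Thus $\hh[u]\le\|u\|_p^p\le Cm$. The lower bound follows from \eqref{nehari} and $\|u\|_p^2\le C\hh[u]$.
\end{proof}

\begin{Lemma}\label{massbound}
Every $u\in\Sc$ satisfies $\int u\le C$.
\end{Lemma}

\begin{proof}
Apply Lemma \ref{odd} to the dilates of a fixed odd function supported in $B_1\setminus\{0\}$. This gives $(p-1)u(r)^{p-2}\le1+Cr^{-2s}$. Since $p>2$, there are $L>0$ and $\theta<1$, independent of $u$, with $F(u)\le\theta u$ for $r\ge L$.

By Lemma \ref{integr}, $(1-\theta)\int_{B_r^c}u\le\Phi_u(r)$ for a.e.\ $r\ge L$. Integrate this over $B_{2L}\setminus B_L$, and use \eqref{flux} and \eqref{apriori}. For $m=\int u$ we get
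\[
m\le CM_u(2L)\le Cm^{2/p}.
\]
As $2/p<1$, this bounds $m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2} (2)}

Let $\mathcal P=\{m>0:\rho(m)>0\}$. By Lemmas \ref{integr} and \ref{structure} and Proposition \ref{shoot},
\[
\Sc=\{u_m:\ m>0,\ m\notin\mathcal P\},\qquad \int u_m=m.
\]
In particular, $u_{m_*}=Q$ and $m_*\notin\mathcal P$. The set $\mathcal P$ is open, since $m\in\mathcal P$ means that $\Lambda_{m,u_m}(r)>0$ for some $r$. It contains no small $m$, by Lemma \ref{plateau}. It contains all large $m$, by Lemma \ref{massbound}.

Let $m>0$ be a boundary point of $\mathcal P$. Then $u_m\in\Sc$, and $u_m$ is the $L^1$ limit of functions $u_{m_n}$ with $m_n\in\mathcal P$. These are bounded in $X$, by Lemma \ref{plateau}. Hence $u_m\in X$. Theorem \ref{thm2} (1) gives $u_m=Q$, so $m=m_*$.

Thus $\mathcal P$ is relatively open and closed in each of the intervals $(0,m_*)$ and $(m_*,\infty)$. It follows that $\mathcal P=(m_*,\infty)$, and so $\Sc=\{u_m:0<m\le m_*\}$. The mass is continuous on $L^1$, and its inverse $m\mapsto u_m$ is continuous by Proposition \ref{shoot}. \qed

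\appendix
\section{Symmetry and Monotonicity of Decaying Solutions}\label{app}

Let $0\le f\in L^1_{\rm loc}(\R^d)$ be radial, bounded near infinity, and not identically zero. Then
\begin{equation}\label{Kmon}
\begin{aligned}
&\partial_r(K*f)>0\ \text{ for }0<r<\varrho,&&\text{if $f=0$ in }B_\varrho;\\
&\partial_r(K*f)<0\ \text{ for }r>\varrho,&&\text{if $f=0$ outside }B_\varrho.
\end{aligned}
\end{equation}
Indeed, $\Delta K>0$ in $\R^d_*$, so $r^{d-1}\partial_r(K*f)$ is strictly increasing on these intervals. It vanishes at $0$ in the first case and at infinity in the second.

The next lemma is a version of the direct method of moving planes \cite{BN,CLL,JW}; compare \cite[Lemma A.3]{GWZ}. The classical device of adding a multiple of the fundamental solution makes any condition at the pole unnecessary.

\begin{Lemma}\label{mp}
Let $0<\varrho\le\infty$. Let $0\le y\in L^1_{\rm loc}(\R^d)\cap C(\R^d_*)$ be nonzero, vanish outside $B_\varrho$, and tend to $0$ at infinity. If $\varrho<\infty$, assume that $y$ is radial. Suppose that $y\in C^{2s+\epsilon}_{\rm loc}(B_\varrho\setminus\{0\})$ and
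\[
\Ds y=f(|x|,y)\quad\text{in }B_\varrho\setminus\{0\}.
\]
Assume that $f(r,t)$ is nonincreasing in $r$ for $t\ge0$, and Lipschitz in $t$ uniformly on each set $\{\delta\le r<\varrho,\ 0\le t\le1/\delta\}$. If $\varrho=\infty$, assume also that $f$ is nonincreasing in $t$ for large $r$ and small $t$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $y$ is radial, and is positive and strictly decreasing in $B_\varrho\setminus\{0\}$.
\item[(b)] $y$ is not radial. For some unit vector $e$ and some $\lambda>0$, it is symmetric about $\{x\cdot e=\lambda\}$ and satisfies $y(\lambda e)>y(2\lambda e)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix a unit vector $e$. For $0<\lambda<\varrho$, let $x^\lambda$ be the reflection of $x$ in $\{x\cdot e=\lambda\}$, and put
\[
\Sigma_\lambda=\{x\cdot e>\lambda\}\setminus\{2\lambda e\},\qquad w_\lambda(x)=y(x^\lambda)-y(x),\qquad D_\lambda=\{x\in\Sigma_\lambda:w_\lambda(x)<0\}.
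\]
Note that $D_\lambda\subset B_\varrho$. For an antisymmetric function $w$ and $x\in\Sigma_\lambda$,
\begin{equation}\label{anti}
\Ds w(x)=\mathrm{p.v.}\!\int_{\Sigma_\lambda}\big(w(x)-w(z)\big)\big(K(x-z)-K(x-z^\lambda)\big)dz+2w(x)\int_{\Sigma_\lambda}K(x-z^\lambda)\,dz.
\end{equation}
Fix $\lambda_1>0$. The assumptions on $f$ give constants $C,L$ such that, for all $\lambda\ge\lambda_1$,
\begin{equation}\label{lin}
\Ds w_\lambda\ge C\mathbf 1_{B_L}w_\lambda\quad\text{in }D_\lambda.
\end{equation}

We claim that $D_\lambda$ is empty if $|D_\lambda\cap B_{L+1}|$ is small enough, uniformly in $\lambda\ge\lambda_1$. Suppose that $\mu:=\inf_{\Sigma_\lambda}w_\lambda<0$. This infimum is finite, since $y$ is bounded on $\Sigma_\lambda$. Put
\[
w=w_\lambda+\varepsilon\big(|x^\lambda|^{2s-d}-|x|^{2s-d}\big).
\]
The added term is antisymmetric, positive and $s$-harmonic in $\Sigma_\lambda$, and it blows up at $2\lambda e$. For small $\varepsilon>0$, $w$ attains its minimum over $\Sigma_\lambda$ at some $x\in D_\lambda$, and $w(x)\le\mu/2$. By \eqref{lin} and \eqref{anti},
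\[
C\mu\mathbf 1_{B_L}(x)\le\Ds w(x)\le\frac\mu2\int_{\R^d\setminus D_\lambda}K(x-z)\,dz.
\]
This is impossible if $x\notin B_L$. If $x\in B_L$, it is impossible once $|D_\lambda\cap B_{L+1}|$ is small, because $K$ is not integrable at $0$. The claim follows. In particular, $w_\lambda\ge0$ in $\Sigma_\lambda$ for all $\lambda$ close to $\varrho$, or all large $\lambda$ if $\varrho=\infty$.

Suppose that $w_\lambda\ge0$ in $\Sigma_\lambda$ and $w_\lambda\not\equiv0$. At a zero of $w_\lambda$ in $\Sigma_\lambda\cap B_\varrho$, formula \eqref{anti} would give $\Ds w_\lambda<0$, while the equation gives $\Ds w_\lambda\ge0$. So $w_\lambda>0$ in $\Sigma_\lambda\cap B_\varrho$. Then $\mathbf 1_{D_{\lambda'}}\to0$ a.e.\ as $\lambda'\to\lambda$. By the claim, $w_{\lambda'}\ge0$ in $\Sigma_{\lambda'}$ for $\lambda'$ near $\lambda$.

Since $y$ is nonzero and decays, it cannot be symmetric about two parallel hyperplanes. So $w_\lambda\equiv0$ for at most one $\lambda>0$, and for none if $y$ is radial. Call this value $\lambda_0(e)$, and put $\lambda_0(e)=0$ if there is none. By connectedness, $w_\lambda>0$ in $\Sigma_\lambda\cap B_\varrho$ for all $\lambda\in(\lambda_0(e),\varrho)$.

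If $\lambda_0(e)=0$ for all $e$, then $y(x)>y(z)$ whenever $0<|x|<|z|<\varrho$, which gives (a). Otherwise (b) holds with $\lambda=\lambda_0(e)$, because $w_{3\lambda/2}(2\lambda e)>0$.
\end{proof}

\begin{Lemma}\label{trans}
Let $z\in L^1_{\rm loc}(\R^d)$ be radial, nonzero, bounded near infinity, and smooth near the sphere $\{r=\varrho\}$. Suppose that $z\ge0$ in $B_\varrho$, $z\le0$ outside $B_\varrho$, and $z'(\varrho)=0$. Then $\partial_r\Ds z(\varrho)>0$.
\end{Lemma}

\begin{proof}
The sign conditions force $z(\varrho)=z''(\varrho)=0$. Let $\chi$ be an even cutoff on $\R$ that is nonincreasing on $(0,\infty)$, and put $z_\delta=\big(1-\chi((r-\varrho)/\delta)\big)z$. Then $z-z_\delta\to0$ in $C^\sigma$ for every $\sigma<3$. Since $1+2s<3$, it follows that $\partial_r\Ds z_\delta(\varrho)\to\partial_r\Ds z(\varrho)$. On the other hand,
\[
\partial_r\Ds z_\delta(\varrho)=-\partial_r\big(K*(z_\delta)_+\big)(\varrho)+\partial_r\big(K*(z_\delta)_-\big)(\varrho).
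\]
By \eqref{Kmon}, this is positive for small $\delta$, and it does not decrease as $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $u$ be a decaying solution. By interior regularity, $u\in C^{2s+\epsilon}_{\rm loc}(\R^d_*)$. At a zero of $u$ we would have $\Ds u<0$, contrary to \eqref{eq}. So $u$ is positive, and hence smooth, in $\R^d_*$.

Apply Lemma \ref{mp} with $f(r,t)=ar^{-2s}t+t^{p-1}-t$. If $a>0$, alternative (b) is impossible, since the equation would give $a(|x^\lambda|^{-2s}-|x|^{-2s})u\equiv0$. Hence $u\in\Sc$.

For every $\tau$, the lemma shows that each $u\in\Sc$ is strictly decreasing. It is then integrable by Lemma \ref{integr}, whose proof uses only \eqref{flux}. Suppose that $u'(\varrho)=0$ for some $\varrho>0$. Lemma \ref{trans}, applied to $u-u(\varrho)$, gives $\partial_r\Ds u(\varrho)>0$. By \eqref{eq}, this derivative equals $-2sa\varrho^{-2s-1}u(\varrho)\le0$. Hence $u'<0$.

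Finally, let $a=0$ and suppose that (b) holds. By the reflection symmetry, $u$ is bounded near $0$. Cutting off a test function in $B_\delta$ produces an error $O(\delta^{d-2s})$. So the equation holds in all of $\R^d$, and $u$ is continuous there. Translate $u$ so that its maximum is attained at $0$, and apply Lemma \ref{mp} again. Now (b) would give $u(\lambda e)>u(2\lambda e)=u(0)$, so (a) holds. The translate belongs to $\Sc$. It is bounded and integrable, and therefore belongs to $H^{2s}(\R^d)\subset X$ by the equation.
\end{proof}

\end{document}
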